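\documentclass[12pt]{amsart}
\usepackage{amsthm,amsmath,amssymb}

\theoremstyle{definition}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{corollary}[equation]{Corollary}
\newtheorem{example}[equation]{Example}
\newtheorem{definition}[equation]{Definition}
\numberwithin{equation}{section}

\begin{document}

\title{A Lefschetz theorem for subvarieties of low degree}
\author{Claude}
\date{Autonomous unpublished manuscript}

\thanks{We work over $\mathbb{C}$. Varieties and subvarieties are
irreducible and reduced, but need not be normal.}

\begin{abstract}
Let $X$ be any smooth divisor of large degree $d$ in a smooth
projective variety $W$. We prove that every subvariety of $X$ of
dimension greater than $\frac{1}{2}\dim(X)$ and degree at most
$d^{2}/33$ is cut out by a unique subvariety of $W$. The bound on the
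dimension and the exponent $2$ are optimal.
\end{abstract}

\maketitle

\section{Introduction}
\label{section:intro}

Let $W\subset\mathbb{P}^{N}$ be a smooth variety of dimension
$n+1\geqslant 4$, let $H$ be its hyperplane section, and let $X$ be a
smooth divisor in $|dH|$. By the Lefschetz theorem, every divisor class
on $X$ comes from $W$. The weak Lefschetz conjecture for Chow groups
predicts the same, with rational coefficients, for cycles of any
codimension $c<n/2$ (see \cite{Har75}, \cite{Nor93}).

In birational geometry one needs the subvarieties themselves, and not
only their classes. For instance, the classification of Halphen pencils
on quartic threefolds in \cite{ChKa08} starts with the curves that are
non-terminal centers. These have degree at most $4$ and are treated one
by one. On hypersurfaces of higher index the centers have larger degree,
and a uniform description is needed. For general hypersurfaces, Chen and
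Yang obtained such a description in \cite{ChYa25}.

\begin{theorem}
\label{theorem:Chen-Yang}
Fix $n$ and $s$. Let $X\subset\mathbb{P}^{n+1}$ be a general hypersurface
of degree $d\gg 0$. Then every subvariety of $X$ of positive dimension
and degree at most $sd$ is, up to embedded components, the intersection
of $X$ with a subvariety of $\mathbb{P}^{n+1}$.
\end{theorem}

This fails for special smooth hypersurfaces.

\begin{example}
\label{example:Fermat}
If $n$ is even, the smooth hypersurface
$$
x_{0}^{d}-x_{1}^{d}+\cdots+x_{n}^{d}-x_{n+1}^{d}=0
$$
contains the linear space $x_{0}-x_{1}=\cdots=x_{n}-x_{n+1}=0$ of
dimension $n/2$.
\end{example}

We show that above the middle dimension there are no exceptions, for any
ambient variety, and for degrees up to a constant times $d^{2}$. Below,
$X\cdot Y$ denotes the intersection cycle.

\begin{theorem}
\label{theorem:main}
There is a number $d_{0}$, depending only on $W\subset\mathbb{P}^{N}$,
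such that for every $d\geqslant d_{0}$, every smooth $X\in|dH|$ and every
$0<c<n/2$, the map $Y\mapsto X\cdot Y$ is a bijection between
\begin{itemize}
\item the subvarieties $Y\subset W$ of codimension $c$ and degree at most $d/33$,
\item the subvarieties $Z\subset X$ of codimension $c$ and degree at most $d^{2}/33$.
\end{itemize}
If $W=\mathbb{P}^{n+1}$, this holds for all $d$.
\end{theorem}

Proposition~\ref{proposition:effective} makes $d_{0}$ explicit. The
theorem implies that the class of every such $Z$ lies in the image of
$\mathrm{CH}^{c}(W)$, with integral coefficients. It also contains a
Bertini theorem with no generality assumption: the cycle $X\cdot Y$ is
irreducible and reduced for every smooth $X$.

By Example~\ref{example:Fermat}, one cannot allow $c=n/2$. The degree
bound has the right order too.

\begin{theorem}
\label{theorem:sharp}
Suppose that $2\leqslant c<n/2$ and $d>n$. Then a general hypersurface
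$X\subset\mathbb{P}^{n+1}$ of degree $d$ contains a subvariety of
codimension $c$ and degree less than $nd^{2}$ that is not of the form
$X\cdot Y$ for any subvariety $Y\subset\mathbb{P}^{n+1}$.
\end{theorem}

\begin{definition}
The sectional genus $g(Z)$ of a subvariety $Z\subset\mathbb{P}^{N}$ of
positive dimension is the geometric genus of its general curve section.
\end{definition}

Theorem~\ref{theorem:main} rests on a lower bound for $g(Z)$ that holds
in all degrees. For hypersurfaces it reads as follows. Linear sections
give equality.

\begin{theorem}
\label{theorem:genus}
Let $X\subset\mathbb{P}^{n+1}$ be a smooth hypersurface of degree
$d\geqslant 2$, and let $Z\subset X$ be a subvariety of dimension greater
than $n/2$. Then
$$
2g(Z)-2\geqslant(d-3)\deg(Z).
$$
\end{theorem}

Here are two applications to birational geometry.

\begin{corollary}
\label{corollary:fibrations}
Suppose that $d\geqslant d_{0}$. Let $\psi\colon X\dashrightarrow B$ be a
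dominant rational map with $0<\dim(B)<n/2$, whose general fiber is
irreducible of degree at most $d^{2}/33$. Then $\psi$ is the restriction
of a rational map $W\dashrightarrow B$ such that the closure $Y$ of a
general fiber cuts out exactly the closure $X\cdot Y$ of the
corresponding fiber of $\psi$.
\end{corollary}

\begin{corollary}
\label{corollary:centers}
Let $X\subset\mathbb{P}^{n+1}$ be a smooth hypersurface of degree
$d\geqslant 2$.
\begin{itemize}
\item Let $D\sim_{\mathbb{Q}}\lambda H$ be an effective
$\mathbb{Q}$-divisor. Then every component of the non-klt locus of
$(X,D)$ has codimension at most $\lambda$ or at least $n/2$.
\item Suppose that $r=n+2-d$ is positive and $d\geqslant 33r^{2}$. Let
$\mathcal{M}$ be a linear system without fixed components such that
$K_{X}+\mu\mathcal{M}\sim_{\mathbb{Q}}0$. Then every non-terminal center
of $(X,\mu\mathcal{M})$ of codimension two is cut out by a subvariety of
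$\mathbb{P}^{n+1}$ of degree at most $r^{2}$.
\end{itemize}
\end{corollary}

The first assertion is an analogue of a result on projective space in
\cite{dFEM03}. The second applies to Halphen pencils, but we do not
obtain a classification of these pencils.

We prove the genus bound in Section~\ref{section:inequality}. The idea is
close to Zak's theorem on tangencies \cite{Zak93}. In
Sections~\ref{section:points} and~\ref{section:lifting} we show that a
variety of large sectional genus is a divisor in a variety of small
degree. This principle goes back to Castelnuovo and Halphen, and the
lifting method goes back to Roth and Laudal (see \cite{GrPe78},
\cite{Lau78}, \cite{ChCi93}). We include proofs in order to have
constants that do not depend on $N$.

\section{Key inequality}
\label{section:inequality}

Choose an integer $a\geqslant 0$ such that $T_{W}(a-1)$ is globally
generated. If $W=\mathbb{P}^{n+1}$, we take $a=0$. Thus, the following
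result contains Theorem~\ref{theorem:genus}.

\begin{proposition}
\label{proposition:genus}
Suppose that $d\geqslant 2$. Let $Z\subseteq X$ be a subvariety of
codimension $c<n/2$. Then
$$
2g(Z)-2\geqslant(d-ca-3)\deg(Z).
$$
\end{proposition}

We need a fact about Chern classes.

\begin{lemma}
\label{lemma:Chern}
Let $V$ be a smooth projective variety of dimension $m$, let $H$ be a nef
and big divisor on $V$, and let $E$ be a globally generated vector bundle
of rank $k\leqslant m$. Suppose that there is a surjection
$E\to\mathcal{O}_{V}(lH)$ with $l>0$. Then
$$
c_{1}(E)\cdot H^{m-1}\geqslant lH^{m}.
$$
\end{lemma}

\begin{proof}
Put $\gamma_{i}=c_{i}(E)\cdot H^{m-i}$. Choose an exact sequence
$$
0\to S\to\mathcal{O}_{V}^{\oplus(k+u)}\to E\to 0
$$
with $u\geqslant 1$. On the bundle of lines in $S$, the class
$\xi=c_{1}(\mathcal{O}(1))$ is nef. The Segre classes of $S$ are the
Chern classes of $E$, so that
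$$
\gamma_{i}=\xi^{u-1+i}\cdot H^{m-i}\geqslant 0.
$$
The Khovanskii--Teissier inequalities (see \cite[\S1.6]{Laz04}) give
$$
\gamma_{0}\gamma_{i+1}\leqslant\gamma_{1}\gamma_{i}
$$
for $0\leqslant i<m$. Indeed, for two ample classes this is the
log-concavity of their mixed intersection numbers, and the nef case
follows by taking a limit.

The bundle $E^{\vee}(lH)$ has a nowhere vanishing section. Hence its top
Chern class vanishes. Intersecting this class with $H^{m-k}$, we get
$$
\sum_{i=0}^{k}(-1)^{i}\frac{\gamma_{i}}{l^{i}}=0.
$$
Suppose that $\gamma_{1}<l\gamma_{0}$. Then the numbers
$\gamma_{i}/l^{i}$ are non-negative and non-increasing. So the sum is at
least $\gamma_{0}-\gamma_{1}/l>0$, a contradiction.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{proposition:genus}]
Put $m=n-c$ and $\delta=\deg(Z)$. Choose a resolution $f\colon V\to Z$ on
which the Gauss map of $Z$ is regular. Then the tangent bundle of the
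smooth locus of $Z$ extends to a subbundle $T\subseteq f^{*}T_{X}$ of
rank $m$. Put
$$
E=\big(f^{*}T_{W}/T\big)\otimes\mathcal{O}_{V}\big((a-1)H\big).
$$
This bundle is globally generated and has rank $c+1\leqslant m$. Since
$X$ is smooth, we have $T_{W}|_{X}/T_{X}\cong\mathcal{O}_{X}(dH)$.
Therefore $E$ surjects onto $\mathcal{O}_{V}((d+a-1)H)$, and
Lemma~\ref{lemma:Chern} gives
$$
\Big(-f^{*}K_{W}-c_{1}(T)+(c+1)(a-1)H\Big)\cdot H^{m-1}\geqslant(d+a-1)\delta.
$$
The differential $T_{V}\to T$ is generically an isomorphism, so that
$K_{V}+c_{1}(T)$ is effective. The divisor $K_{W}+(n+2)H$ is nef, because
it defines the Gauss map of $W$. Hence
$$
K_{V}\cdot H^{m-1}\geqslant\big(d-c(a-1)-n-2\big)\delta.
$$
By Bertini's theorem and adjunction, we have
$$
2g(Z)-2=K_{V}\cdot H^{m-1}+(m-1)\delta\geqslant(d-ca-3)\delta.
$$
\end{proof}

A curve of degree $\delta$ and geometric genus $g$ satisfies
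$2g-2\leqslant\delta(\delta-3)$. This gives the following.

\begin{corollary}
\label{corollary:degree}
In Proposition~\ref{proposition:genus}, we have $\deg(Z)\geqslant d-ca$.
\end{corollary}

\section{Points}
\label{section:points}

In this section and the next one, the varieties $X$ and $W$ play no role.
Our goal is the following result.

\begin{proposition}
\label{proposition:Halphen}
Let $Z\subset\mathbb{P}^{N}$ be a subvariety of degree $\delta$ and
dimension $m$, where $1\leqslant m\leqslant N-2$. Suppose that
$$
2g(Z)-2\geqslant(b-3)\delta
\quad\text{and}\quad
\delta\leqslant b^{2}/32
$$
for a positive integer $b$. Then $Z$ lies in a subvariety of dimension
$m+1$ and degree less than $b/12$.
\end{proposition}

Let $A\colon\mathbb{C}^{N+1}\to\mathbb{C}^{m+3}$ be a general linear map.
It projects $Z$ birationally onto a subvariety
$Z_{A}\subset\mathbb{P}^{m+2}$ of degree $\delta$. Let
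$\Gamma\subset\mathbb{P}^{2}$ be a general plane section of $Z_{A}$. It
consists of $\delta$ points. As the plane varies, the monodromy acts on
$\Gamma$ as the full symmetric group (see \cite[Chapter~III]{ACGH}).

Let $\sigma$ be the smallest degree of a plane curve containing $\Gamma$.
Then $\sigma(\sigma+1)/2\leqslant\delta$, which gives
\begin{equation}
\label{equation:sigma}
\sigma<b/4.
\end{equation}

\begin{lemma}
\label{lemma:two-curves}
Suppose that $\Gamma$ lies on two curves of degrees $\sigma$ and $u$
without common components. Then $\sigma+u\geqslant b/2+2$.
\end{lemma}

\begin{proof}
Put $\tau=\lfloor(b-1)/2\rfloor$. Since $b^{2}\geqslant 32$, we have
$\tau\geqslant 2$. We may identify $\Gamma$ with a divisor in $|H|$ on
the normalization $C$ of a general curve section of $Z$.

The divisor $(\tau-1)H$ is effective of degree at most $g(C)-1$, so it is
special. Hence there is $j\geqslant\tau$ such that
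$H^{1}(C,(j-1)H)\ne 0$ and $H^{1}(C,jH)=0$. Then the restriction
$$
H^{0}\big(C,jH\big)\to H^{0}\big(\Gamma,jH\big)
$$
is not surjective. So $\Gamma$ fails to impose independent conditions on
plane curves of degree $j$.

On the other hand, a complete intersection of type $(\sigma,u)$ imposes
independent conditions in all degrees starting from $\sigma+u-2$, and so
does every subscheme of it. Therefore
$\sigma+u-3\geqslant j\geqslant b/2-1$.
\end{proof}

\begin{lemma}
\label{lemma:unique-curve}
There is a unique curve $D$ of degree $\sigma$ containing $\Gamma$, and
it is irreducible and reduced.
\end{lemma}

\begin{proof}
By \eqref{equation:sigma} and Lemma~\ref{lemma:two-curves}, the linear
system of curves of degree $\sigma$ through $\Gamma$ has a non-zero fixed
part. This part contains a point of $\Gamma$ by the minimality of
$\sigma$, and then it contains all of $\Gamma$ by monodromy. Using
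minimality again, we see that the system consists of one reduced curve
$D$.

By minimality, each component of $D$ contains a point of $\Gamma$ that
lies on no other component. By monodromy, every point of $\Gamma$ lies on
exactly one component. So the components define a partition of $\Gamma$
that is invariant under the symmetric group. If $D$ is reducible, all
parts are single points. Then $2\leqslant\delta\leqslant\sigma$, which
contradicts $\sigma(\sigma+1)/2\leqslant\delta$.
\end{proof}

\begin{lemma}
\label{lemma:small-sigma}
We have $\sigma<b/12$ and $\delta>4\sigma^{2}$.
\end{lemma}

\begin{proof}
Put $u=\lfloor\delta/\sigma+(\sigma-1)/2\rfloor$. Then
$u\geqslant\sigma$, and
$$
h^{0}\big(D,\mathcal{O}_{D}(u)\big)=\sigma u-\frac{\sigma(\sigma-3)}{2}>\delta.
$$
So $\Gamma$ lies on a curve of degree $u$ that does not contain $D$.
Lemma~\ref{lemma:two-curves} gives
\begin{equation}
\label{equation:b}
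b<\frac{2\delta}{\sigma}+3\sigma.
\end{equation}
Since $\delta\leqslant b^{2}/32$, it follows that
$(b-4\sigma)(b-12\sigma)>0$. Hence $b>12\sigma$ by
\eqref{equation:sigma}. Now \eqref{equation:b} gives
$2\delta>9\sigma^{2}$.
\end{proof}

\section{Lifting}
\label{section:lifting}

We keep the setting of Section~\ref{section:points}. We first undo the
linear sections, and then undo the projection.

\begin{lemma}
\label{lemma:sections}
Let $V\subset\mathbb{P}^{M}$, where $M\geqslant 3$, be a subvariety of
codimension two and degree greater than $\sigma(\sigma+1)$. Suppose that
its general hyperplane section lies on an irreducible and reduced
hypersurface of degree $\sigma$ in $\mathbb{P}^{M-1}$. Then $V$ lies on
an irreducible and reduced hypersurface of degree $\sigma$.
\end{lemma}

\begin{proof}
Put $x=(x_{0},\ldots,x_{M-1})$, and write a general hyperplane as
$x_{M}=\sum t_{i}x_{i}$. By B\'ezout's theorem, every form of degree at
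most $\sigma+1$ that vanishes on the section of $V$ vanishes on the given
hypersurface. In particular, this hypersurface is unique. So it is
defined by an irreducible polynomial $G(t,x)$ that is homogeneous of
degree $\sigma$ in $x$.

Consider the map
$$
\rho(t,x)=\Big(x,\sum t_{i}x_{i}\Big)\in\mathbb{C}^{M+1}.
$$
Over $x\ne 0$ it is a bundle of affine spaces. The tangent spaces of its
fibers are spanned by the vector fields
$$
v_{ij}=x_{j}\frac{\partial}{\partial t_{i}}-x_{i}\frac{\partial}{\partial t_{j}}.
$$
The polynomial $G$ vanishes on the preimage of the cone over $V$, and
hence so does $v_{ij}G$. The latter has degree $\sigma+1$ in $x$, so it
is divisible by $G$. Thus $\{G=0\}$ is a union of fibers of $\rho$. It is
therefore the preimage of the cone over an irreducible hypersurface
containing $V$. A general hyperplane section of this hypersurface has
degree $\sigma$.
\end{proof}

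Applying Lemma~\ref{lemma:sections} repeatedly, we see that $Z_{A}$ lies
on a hypersurface $S_{A}\subset\mathbb{P}^{m+2}$ of degree $\sigma$ that
is irreducible and reduced. By Lemma~\ref{lemma:small-sigma} and
B\'ezout's theorem,
\begin{equation}
\label{equation:Bezout}
\text{a form of degree at most $4\sigma$ vanishing on $Z_{A}$ vanishes on $S_{A}$.}
\end{equation}
In particular, the hypersurface $S_{A}$ is unique. So it is given by an
irreducible polynomial $G(A,y)$ in the entries $a_{ij}$ of $A$ and the
coordinates $y_{i}$ on $\mathbb{C}^{m+3}$.

\begin{lemma}
\label{lemma:projections}
There is a subvariety $Y\subset\mathbb{P}^{N}$ containing $Z$ such that a
general $A$ projects $Y$ birationally onto $S_{A}$.
\end{lemma}

\begin{proof}
We work with affine cones, and denote them by the same letters. We may
assume that $G_{0}=\partial G/\partial y_{0}$ is not zero. By
\eqref{equation:Bezout}, it does not vanish identically on $Z_{A}$ for
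general $A$.

Put $\Phi(A,x)=G(A,Ax)$. If $x\in Z$, then $\Phi(A,x)=0$ for all $A$. So
all derivatives of $\Phi$ with respect to the $a_{ij}$ vanish on $Z$. We
have
\begin{equation}
\label{equation:derivative}
\frac{\partial\Phi}{\partial a_{0j}}(A,x)=\frac{\partial G}{\partial a_{0j}}(A,Ax)+x_{j}G_{0}(A,Ax).
\end{equation}
Define a rational map $\phi_{A}\colon S_{A}\dashrightarrow\mathbb{C}^{N+1}$,
homogeneous of degree one, by
$$
\phi_{A}(y)_{j}=-\frac{1}{G_{0}(A,y)}\,\frac{\partial G}{\partial a_{0j}}(A,y).
$$
Then $\phi_{A}(Ax)=x$ for general $x\in Z$. Let $\mathcal{A}$ be the
affine space of all matrices $A$, and let
$\mathcal{Y}\subset\mathcal{A}\times\mathbb{C}^{N+1}$ be the closure of
the set of pairs $(A,\phi_{A}(y))$ with $y\in S_{A}$. It is irreducible
and contains $\mathcal{A}\times Z$.

Fix a general $A$. Let $P(x,y)$ be a homogeneous polynomial of total
degree at most $\sigma$ and of degree at most $2$ in $x$. Suppose that
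$P(x,Ax)$ vanishes on $Z$. Then
$$
G_{0}(A,y)^{2}\,P\big(\phi_{A}(y),y\big)
$$
is a form in $y$ of degree at most $3\sigma-2$ that vanishes on $Z_{A}$.
By \eqref{equation:Bezout}, we get $P(\phi_{A}(y),y)=0$ on $S_{A}$.

We use this observation twice. First, apply it to the coordinates of
$Ax-y$. It gives $A\phi_{A}(y)=y$ on $S_{A}$. Hence the fiber of
$\mathcal{Y}$ over $A$ projects birationally onto $S_{A}$, and
$\mathcal{Y}$ has codimension $N-m-1$.

Second, the polynomial $\Phi$ and its derivatives of order one and two
with respect to the $a_{ij}$ have the form $P(x,Ax)$ with $P$ as above.
So they all vanish on $\mathcal{Y}$.

Consider differentials with respect to $x$ at a general point of
$\mathcal{Y}$. The differential of $\Phi$ is non-zero and vanishes on
$\ker(A)$. By \eqref{equation:derivative}, the differential of
$\partial\Phi/\partial a_{0j}$ restricts to $G_{0}\,dx_{j}$ on $\ker(A)$.
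Together they span a space of dimension at least
$$
1+\dim\ker(A)=N-m-1.
$$
Thus $\Phi$ and its first derivatives generate the ideal of $\mathcal{Y}$
near this point. Since the second derivatives also vanish on
$\mathcal{Y}$, every vector field $\partial/\partial a_{ij}$ is tangent
to $\mathcal{Y}$. Therefore $\mathcal{Y}=\mathcal{A}\times Y$ for a cone
$Y$, which has the required properties.
\end{proof}

The variety $Y$ has dimension $m+1$ and does not depend on $A$. So it
misses the center of a general projection $A$, and
$\deg(Y)=\sigma<b/12$. This proves Proposition~\ref{proposition:Halphen}.

\section{Residual components}
\label{section:residual}

Proposition~\ref{proposition:Halphen} will exhibit $Z$ as a component of
a cycle $X\cdot Y$. To exclude other components, we show that each
component takes more than half of the degree.

\begin{lemma}
\label{lemma:Hodge}
Let $Z\subset Y\subset\mathbb{P}^{N}$ be subvarieties of dimensions $m$
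and $m+1$, where $1\leqslant m\leqslant N-2$. Put $\delta=\deg(Z)$ and
$s=\deg(Y)$. Suppose that $2g(Z)-2\geqslant(b-3)\delta$ and
$s\leqslant b/2$. Then
$$
\delta\geqslant s(b+1-s).
$$
\end{lemma}

\begin{proof}
Taking general linear sections and a general projection, we may assume
that $Z$ is a curve and $Y$ is a surface in $\mathbb{P}^{3}$. Let $S$ be
a surface of the smallest degree $\sigma\leqslant s$ that contains $Z$.
Then $S$ is irreducible and reduced. The curve $Z$ is not contained in
$\mathrm{Sing}(S)$, since otherwise a partial derivative of the equation
of $S$ would contradict minimality.

Let $\bar{S}$ be the minimal resolution of the normalization of $S$, and
let $\bar{Z}$ be the proper transform of $Z$. Then
$$
K_{\bar{S}}\sim(\sigma-4)H-\Delta,
$$
where $\Delta$ is effective and lies over $\mathrm{Sing}(S)$. Adjunction
and the Hodge index theorem give
$$
(b-3)\delta\leqslant K_{\bar{S}}\cdot\bar{Z}+\bar{Z}^{2}\leqslant(\sigma-4)\delta+\frac{\delta^{2}}{\sigma}.
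$$
Hence $\delta\geqslant\sigma(b+1-\sigma)>\sigma s$. By B\'ezout's
theorem, we have $S=Y$ and $\sigma=s$.
\end{proof}

Now we return to $X\subset W$. Let $a$ be as in
Section~\ref{section:inequality}. Choose $e\geqslant 0$ such that $W$ is
cut out, as a set, by forms of degree at most $e$. If
$W=\mathbb{P}^{n+1}$, we take $a=e=0$.

\begin{proposition}
\label{proposition:effective}
Let $0<c<n/2$, and put $b=d-ca$. Suppose that $b\geqslant 2d/3$ and
$b\geqslant 2e$.
\begin{itemize}
\item Let $Y\subset W$ be a subvariety of codimension $c$ and degree at
most $b/12$. Then $Y\not\subset X$, the cycle $X\cdot Y$ is irreducible
and reduced, and it determines $Y$.
\item Every subvariety $Z\subset X$ of codimension $c$ and degree at most
$b^{2}/32$ equals $X\cdot Y$ for such a subvariety $Y$.
\end{itemize}
\end{proposition}

\begin{proof}
Both assertions are empty if $d=1$, so let $d\geqslant 2$.

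Put $s=\deg(Y)$. If $Y\subset X$, then $Y$ has codimension $c-1$ in $X$,
and $s\geqslant b$ by Corollary~\ref{corollary:degree}. Thus
$Y\not\subset X$.

By Proposition~\ref{proposition:genus} and Lemma~\ref{lemma:Hodge}, every
component of $X\cdot Y$ has degree at least
$$
s(b+1-s)>\frac{11}{12}bs>\frac{1}{2}ds.
$$
The whole cycle has degree $ds$. So it has a single component, which has
multiplicity one.

If $X\cdot Y^{\prime}=X\cdot Y$ and $Y^{\prime}\ne Y$, then
$\deg(Y^{\prime})=s$, and $X\cdot Y$ is a component of
$Y\cap Y^{\prime}$. B\'ezout's theorem gives $ds\leqslant s^{2}$, which
is false. This proves the first assertion.

Let $Z$ be as in the second assertion. By
Propositions~\ref{proposition:genus} and~\ref{proposition:Halphen}, it is
a divisor in a subvariety $Y\subset\mathbb{P}^{N}$ of degree $s<b/12$. By
Lemma~\ref{lemma:Hodge}, we have
$$
\deg(Z)>\frac{11}{12}bs>es.
$$
Hence every form of degree at most $e$ that vanishes on $Z$ vanishes on
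$Y$. This gives $Y\subset W$. By the first assertion, we have
$Z=X\cdot Y$.
\end{proof}

Since $c<n/2$, the ratio $b/d$ tends to $1$ as $d$ grows, uniformly in
$c$. For large $d$, the hypotheses of
Proposition~\ref{proposition:effective} hold, and we have
$b^{2}/32\geqslant d^{2}/33$ and $b/12\geqslant d/33$. If
$W=\mathbb{P}^{n+1}$, then $b=d$, and all this holds for every $d$. Since
$\deg(X\cdot Y)=d\deg(Y)$, Theorem~\ref{theorem:main} follows.

\section{Subvarieties that do not extend}
\label{section:example}

We now prove Theorem~\ref{theorem:sharp}. Curves on threefold
hypersurfaces that are not cut out by surfaces were found by Voisin in
\cite{Voi89}, and our example is in the same spirit.

Put $m=n-c$ and $P=\mathbb{P}^{1}\times\mathbb{P}^{m+1}$. Then
$\dim(P)=m+2\leqslant n$. A general projection of the Segre embedding
gives a finite morphism
$$
\nu\colon P\to\mathbb{P}^{n+1}
$$
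that is birational onto a variety $V$ of degree $m+2$.

Let $X$ be a general hypersurface of degree $d>n$. Then
$X^{\prime}=\nu^{-1}(X)$ is a smooth divisor of bidegree $(d,d)$. Since
$$
H^{1}\big(P,\mathcal{O}_{P}(-2,0)\big)\ne 0
\quad\text{and}\quad
H^{1}\big(P,\mathcal{O}_{P}(d-2,d)\big)=0,
$$
a general section of the very ample bundle
$\mathcal{O}_{X^{\prime}}(d-2,d)$ does not extend to $P$. Let
$Z^{\prime}$ be its divisor of zeros, and put $Z=\nu(Z^{\prime})$. Then
$Z$ is a subvariety of $X$ of codimension $c$, the map $P\to V$ is an
isomorphism over the general point of $Z$, and
$$
\deg(Z)<(m+2)d^{2}\leqslant nd^{2}.
$$

Suppose that $Z=X\cdot Y$. The variety $V$ is cut out, as a set, by forms
of degree $m+2$. So if $Y\not\subset V$, then
$$
d\deg(Y)=\deg(Z)\leqslant(m+2)\deg(Y),
$$
which contradicts $d>n$. Thus $Y\subset V$, and its proper transform
$Y^{\prime}$ is a divisor on $P$.

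The projection formula gives $\nu_{*}(X^{\prime}\cdot Y^{\prime})=Z$.
Since $\nu$ is finite, we get $X^{\prime}\cdot Y^{\prime}=Z^{\prime}$.
The restriction $\mathrm{Pic}(P)\to\mathrm{Pic}(X^{\prime})$ is
injective, so $Y^{\prime}$ has bidegree $(d-2,d)$. This contradicts the
choice of $Z^{\prime}$, and proves Theorem~\ref{theorem:sharp}.

\section{Fibrations and centers}
\label{section:applications}

\begin{proof}[Proof of Corollary~\ref{corollary:fibrations}]
By Theorem~\ref{theorem:main}, the closure of the fiber of $\psi$ over a
general point $t\in B$ equals $X\cdot Y_{t}$ for a unique subvariety
$Y_{t}\subset W$, which has degree $s\leqslant d/33$. The graph of
$t\mapsto Y_{t}$ is constructible, so it defines a rational map from $B$
to the Chow variety of $W$. Changing the birational model, we may assume
that $B$ is smooth and projective, and that this map is a morphism.

Let $\mathcal{Y}\subset B\times W$ be the corresponding family, and let
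$q\colon\mathcal{Y}\to W$ be the projection. The variety $\mathcal{Y}$
has dimension $n+1$. Each of its fibers over $B$ is the support of an
effective cycle of degree $s$. By
Proposition~\ref{proposition:effective}, no component of such a cycle
lies in $X$. Counting dimensions, we see that every component of the
Cartier divisor $q^{*}X$ dominates $B$.

Hence, as a cycle, $q^{*}X$ is the graph of $\psi$, and
$q_{*}q^{*}X=X$. By the projection formula, the morphism $q$ is
birational. Its inverse is defined at the general point of $X$ and sends
$X$ to the graph of $\psi$. Composing $q^{-1}$ with $\mathcal{Y}\to B$,
we get the required extension.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{corollary:centers}]
Let $Z$ be a component of the non-klt locus of $(X,D)$ of codimension
$c<n/2$, and put $m=n-c$. Choose $0<t\leqslant 1$ such that $(X,tD)$ is
log canonical and not klt at the general point of $Z$. There, $Z$ is its
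only log canonical center.

Let $\bar{Z}$ be the normalization of $Z$. After the usual perturbation
of $tD$, Kawamata's subadjunction theorem (see \cite{Kaw98} and
\cite[\S8.6]{Kol07}) shows that for every rational $\epsilon>0$ there is
an effective $\mathbb{Q}$-divisor $\Delta$ with
$$
\big(K_{X}+tD+\epsilon H\big)\big\vert_{\bar{Z}}\sim_{\mathbb{Q}}K_{\bar{Z}}+\Delta.
$$
A general curve section of $\bar{Z}$ lies in its smooth locus. Letting
$\epsilon$ tend to zero, we get
$$
2g(Z)-2\leqslant\big(d-n-2+\lambda+m-1\big)\deg(Z)=\big(d-3+\lambda-c\big)\deg(Z).
$$
Then $c\leqslant\lambda$ by Theorem~\ref{theorem:genus}.

For the second assertion, let $Z$ be a non-terminal center of
$(X,\mu\mathcal{M})$ of codimension two. Then
$\mu\,\mathrm{mult}_{Z}(\mathcal{M})\geqslant 1$. For general $M_{1}$ and
$M_{2}$ in $\mathcal{M}$, we have
$$
\deg(Z)\leqslant\mu^{2}M_{1}\cdot M_{2}\cdot H^{n-2}=r^{2}d\leqslant d^{2}/33.
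$$
Since $n\geqslant d-1>4$, Theorem~\ref{theorem:main} gives $Z=X\cdot Y$
with $\deg(Y)\leqslant r^{2}$.
\end{proof}

\begin{thebibliography}{99}

\bibitem{ACGH}
E.~Arbarello, M.~Cornalba, P.~Griffiths, J.~Harris,
\emph{Geometry of algebraic curves I}, Springer, 1985.

\bibitem{ChKa08}
I.~Cheltsov, I.~Karzhemanov,
\emph{Halphen pencils on quartic threefolds}, arXiv preprint, 2008.

\bibitem{ChYa25}
N.~Chen, D.~Yang,
\emph{Subvarieties of low degree on general hypersurfaces},
arXiv:2510.11865.

\bibitem{ChCi93}
L.~Chiantini, C.~Ciliberto,
\emph{A few remarks on the lifting problem},
Ast\'erisque \textbf{218} (1993).

\bibitem{dFEM03}
T.~de~Fernex, L.~Ein, M.~Musta\c{t}\u{a},
\emph{Bounds for log canonical thresholds with applications to birational rigidity},
Math. Res. Lett. \textbf{10} (2003).

\bibitem{GrPe78}
L.~Gruson, C.~Peskine,
\emph{Genre des courbes de l'espace projectif},
Lecture Notes in Math. \textbf{687} (1978).

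\bibitem{Har75}
R.~Hartshorne,
\emph{Equivalence relations on algebraic cycles and subvarieties of small codimension},
Proc. Sympos. Pure Math. \textbf{29} (1975).

\bibitem{Kaw98}
Y.~Kawamata,
\emph{Subadjunction of log canonical divisors II},
Amer. J. Math. \textbf{120} (1998).

\bibitem{Kol07}
J.~Koll\'ar,
\emph{Kodaira's canonical bundle formula and adjunction},
in: Flips for $3$-folds and $4$-folds, Oxford University Press, 2007.

\bibitem{Lau78}
O.~A.~Laudal,
\emph{A generalized trisecant lemma},
Lecture Notes in Math. \textbf{687} (1978).

\bibitem{Laz04}
R.~Lazarsfeld,
\emph{Positivity in algebraic geometry I}, Springer, 2004.

\bibitem{Nor93}
M.~Nori,
\emph{Algebraic cycles and Hodge theoretic connectivity},
Invent. Math. \textbf{111} (1993).

\bibitem{Voi89}
C.~Voisin,
\emph{Sur une conjecture de Griffiths et Harris},
Lecture Notes in Math. \textbf{1389} (1989).

\bibitem{Zak93}
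F.~Zak,
\emph{Tangents and secants of algebraic varieties},
American Mathematical Society, 1993.

\end{thebibliography}

\end{document}
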